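\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\spp}{\mathfrak{sp}}
\newcommand{\kk}{\Bbbk}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Nm}{Nm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
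\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Gelfand-Kirillov conjecture]
{Gelfand-Kirillov conjecture for finite $W$-algebras of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all finite $W$-algebras of semisimple Lie algebras which
satisfy the Gelfand-Kirillov conjecture. For a simple Lie algebra the
conjecture holds in exactly three cases: type $A$, regular nilpotent
elements, and subregular nilpotent elements in type $B$. As a
corollary, the original conjecture holds for a simple Lie algebra if
and only if it is of type $A$. In particular, it fails in the two
cases which had remained open, $\spp_{2n}$ with $n\geqslant2$ and $G_2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a semisimple Lie algebra over an algebraically closed
field $\kk$ of characteristic $0$, and let $e\in\g$ be nilpotent. The
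finite $W$-algebra $U(\g,e)$ is a quantization of the Slodowy slice
$S$ to the orbit of $e$; see Premet \cite{P1} and Gan and Ginzburg
\cite{GG}. It coincides with $U(\g)$ for $e=0$ and with the center of
$U(\g)$ for regular $e$. It is a noetherian domain, and we write
$\cD(\g,e)$ for its skew field of fractions. By a \emph{Weyl field} we
mean the skew field of fractions of a Weyl algebra $A_N(F)$,
$N\geqslant0$, over some extension $F$ of $\kk$.

Gelfand and Kirillov \cite{GK1} conjectured in 1966 that the enveloping
algebra of an algebraic Lie algebra has a Weyl field of fractions, with
$F$ purely transcendental. They proved this for $\gl_n$, $\sll_n$ and
nilpotent Lie algebras. For semisimple Lie algebras they showed that it
becomes true after a finite extension of the center \cite{GK2}. The
first counterexamples, which are not semisimple, were found by Alev,
Ooms and Van den Bergh \cite{AOV}. Premet \cite{P3} disproved the
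conjecture in types $B_n$ ($n\geqslant3$), $D_n$ ($n\geqslant4$), $E_6$,
$E_7$, $E_8$ and $F_4$. His proof reduces the question modulo $p$ to the
rationality of $\kk(\g)$ over its subfield of invariants, which had been
refuted in those types by Colliot-Th\'el\`ene, Kunyavski\u\i, Popov and
Reichstein \cite{CKPR}. Types $C_n$ and $G_2$ were left open, even for
$\spp_4$. In type $C$ the rationality does hold \cite{CKPR}, and this
was taken in \cite{P3} as evidence for the conjecture.

The question has a natural extension to finite $W$-algebras.

\medskip

\emph{Gelfand-Kirillov problem: For which pairs $(\g,e)$ is
$\cD(\g,e)$ a Weyl field?}

\medskip

Futorny, Molev and Ovsienko \cite[Theorem~I]{FMO} gave a positive answer
for all nilpotent elements of $\gl_n$. Petukhov \cite{Pe} deduced from
Premet's theorem a negative answer for the minimal nilpotent orbit in the
types listed above; see also Liu \cite{Li}. Our main result is a complete
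solution of the problem. Write $\g=\bigoplus\g_i$ with $\g_i$ simple and
$e=\sum e_i$, and call the pairs $(\g_i,e_i)$ the \emph{simple factors}
of $(\g,e)$.

\medskip

\noindent{\bf Theorem I.} \textit{The skew field $\cD(\g,e)$ is a Weyl
field if and only if every simple factor $(\g_i,e_i)$ satisfies one of
the following conditions:}
\begin{itemize}
\item[(a)] \textit{$\g_i$ is of type $A$;}
\item[(b)] \textit{$e_i$ is regular;}
\item[(c)] \textit{$\g_i$ is of type $B_n$, $n\geqslant2$, and $e_i$ is
subregular.}
\end{itemize}

\medskip

Here $C_2$ is identified with $B_2$. The center of $\cD(\g,e)$ is always
purely transcendental over $\kk$, so it makes no difference whether this
is required of $F$. We call a pair \emph{listed} if all its simple
factors satisfy (a), (b) or (c). Taking $e=0$ we settle the original
conjecture for all semisimple Lie algebras. The negative answers persist
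after variables are adjoined.

\medskip

\noindent{\bf Theorem II.} \textit{The Gelfand-Kirillov conjecture holds
for a semisimple Lie algebra if and only if all its simple ideals are of
type $A$. In particular, it fails for $\spp_{2n}$, $n\geqslant2$, and for
$G_2$. Moreover, if $(\g,e)$ is not listed, then
$\Frac\big(U(\g,e)\otimes A_m(\kk)\otimes\kk[t_1,\dots,t_l]\big)$ is not
a Weyl field for any $m,l\geqslant0$.}

\medskip

No obstruction to rationality can prove Theorem II in type $C$. The
obstruction that we use depends on the symplectic form, and it also
applies to the Poisson version of the conjecture, which goes back to
Vergne \cite{V}.

\medskip

\noindent{\bf Theorem III.} \textit{If $(\g,e)$ is not listed, then the
Poisson field $\kk(S)$ is not generated over the field of adjoint
invariants by elements $x_i,y_i$ with $\{x_i,x_j\}=\{y_i,y_j\}=0$ and
$\{y_i,x_j\}=\delta_{ij}$.}

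\medskip

The proof of the negative results has three steps. In
Section~\ref{sec:modp} we show that Weyl generators of $\cD(\g,e)$ give
birational Darboux coordinates on a twisted form of a generic symplectic
leaf of $S$. Reduction modulo $p$ is used here as in \cite{P3}. We add to
it the Poisson bracket coming from reduction modulo $p^2$, and a degree
bound which allows us to return to characteristic $0$. These two devices
are borrowed from the work of Belov-Kanel and Kontsevich \cite{BK} and
Tsuchimoto \cite{T} on Weyl algebras.

The main new step is in Section~\ref{sec:lat}. We prove that along any
divisor of the Darboux chart, even one lying at infinity of the leaf, the
generic point of the leaf preserves a self-dual lattice in $\g$. The
argument uses filtrations in the style of Moy and Prasad \cite{MP}, a
lifting of $\sll_2$-triples like that of DeBacker \cite{D}, and an
induction on nilpotent orbits like the one in the reduction theory of
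Babbitt and Varadarajan \cite{BV}. It implies that certain quaternion
algebras are unramified on the Darboux chart, although they may ramify
along other divisors. In Section~\ref{sec:lb} we turn this into a parity
condition on the cohomology of the Springer fiber, which is violated by
every pair that is not listed. Case (c) is treated in
Section~\ref{sec:B}, and the theorems are proved in
Section~\ref{sec:GK}. For case (a) we rely on \cite{FMO}.

\section{Finite $W$-algebras and Slodowy slices}\label{sec:pre}

Let $G$ be the adjoint group of $\g$, $\h$ a Cartan subalgebra and $W$
the Weyl group. We identify $\g$ with $\g^*$ by the Killing form
$(\cdot\,,\cdot)$. Include $e$ in an $\sll_2$-triple $(e,h,f)$; the zero
triple is allowed throughout. After conjugation we may assume that the
triple lies in a split $\Q$-form of $\g$. The constructions below then
make sense over any field of characteristic $0$ or of large
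characteristic.

Let $\g=\bigoplus\g(j)$ be the grading by $\ad h$, let
$\chi=(e,\cdot)$ and $S=e+\g^f$. Let $\m$ be the sum of
$\bigoplus_{j\leqslant-2}\g(j)$ and a rational Lagrangian subspace of
$\g(-1)$ for the form $\chi([\cdot\,,\cdot])$. Put $M=\exp\m$ and
$\m_\chi=\{x-\chi(x)\mid x\in\m\}$. Then
$$U=U(\g,e)=\big(U(\g)/U(\g)\m_\chi\big)^M .$$
This algebra carries the Kazhdan filtration, in which $\g(j)$ has degree
$j+2$. We use the following facts from \cite{P1,GG}; they are also
recalled in \cite[Section~3]{LNSS}.
\begin{itemize}
\item[(i)] The action map $M\times S\to e+\m^\perp$ is an isomorphism, and
$\gr U=\kk[S]$. The Poisson bracket on $\gr U$ is the one obtained from
$\kk[\g]$ by Hamiltonian reduction.
\item[(ii)] The center $Z$ of $U(\g)$ embeds in the center of $U$, with
$\gr Z=\kk[\g]^G$. The adjoint quotient map $S\to\h/W$ is flat with
integral normal fibers, of dimension $2d$, say. We denote its zero fiber
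by $S_0$.
\item[(iii)] The fiber over a regular semisimple class is smooth and
symplectic. Its tangent space at $X$ is $\g^f\cap[\g,X]$, and its form
is the restriction of the form $\omega_X$ on $[\g,X]$ given by
\begin{equation}\label{kks}
\omega_X([a,X],u)=(a,u),\qquad a\in\g,\ u\in[\g,X].
\end{equation}
\end{itemize}
By (ii), $U$ has a basis $\{u_i\}$ over $Z$ whose symbols form a
homogeneous basis of $\kk[S]$ over $\kk[\g]^G$. Put $K=\Frac Z$ and
$\cD=\cD(\g,e)$.

\begin{lem}\label{center}
The center of $\cD$ is $K$. The same holds for reductive $\g$.
\end{lem}

\begin{proof}
Let $z=ab^{-1}$ be central. Write $a=\sum a_iu_i$, $b=\sum b_iu_i$ with
$a_i,b_i\in Z$, and choose $j$ with $\deg b_ju_j=\deg b$. Replacing $z$
by $b_jz-a_j$, we may assume that $a_j=0$. Suppose that $z\ne0$. Its
symbol $\gr a/\gr b$ Poisson commutes with $\kk[S]$, so it lies in
$\Frac\kk[\g]^G$ by (ii) and (iii). Hence $\gr a$ has a nonzero
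coefficient at $\gr u_j$, a contradiction.
\end{proof}

Thus $\cD$ is a Weyl field if and only if it is generated over $K$, as a
skew field, by elements $x_i,y_i$, $1\leqslant i\leqslant N$, with
\begin{equation}\label{weyl}
[x_i,x_j]=[y_i,y_j]=0,\qquad [y_i,x_j]=\delta_{ij}.
\end{equation}
Generation means that each element $u$ of a finite generating set of $U$
satisfies
\begin{equation}\label{gen}
u=P_u(x,y)\,Q_u(x,y)^{-1},\qquad P_u,Q_u\in A_N(K),\quad Q_u\neq0 .
\end{equation}

\begin{remark}\label{special}
The relations \eqref{weyl} and \eqref{gen} can be specialized. Indeed,
write all the elements occurring in them as right fractions, and perform
each addition and multiplication by means of the Ore condition. The
relations then follow from finitely many identities in $U$, together with
the invertibility of finitely many nonzero elements of $U$. They
therefore hold in any ring in which these identities hold and these
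elements are invertible. This is written out in detail in the proof of
\cite[Theorem~2.1]{P3}.
\end{remark}

We call $\mu\in\h$ \emph{strongly regular} if the roots take pairwise
distinct values at $\mu$. If the image of $\mu$ in $\h/W$ is defined over
a field $E$, we denote by $Y_\mu$ the fiber of $S$ over it, regarded as a
symplectic variety over $E$. \emph{Darboux coordinates} on $Y_\mu$ are
rational functions $x_1,\dots,x_d,y_1,\dots,y_d$ which generate
$E(Y_\mu)$ over $E$ and have the standard Poisson brackets.

\begin{defin}
Let $w\in W$ be an involution. We say that $(\g,e)$ \emph{has a
$w$-chart} if there exist a quadratic extension $E'/E$ of fields
containing $\C$, with conjugation $\tau$, and a strongly regular
$\mu\in\h(E')$ with $\tau\mu=w\mu$, such that $Y_\mu$ has Darboux
coordinates over $E$.
\end{defin}

\section{Reduction modulo $p$}\label{sec:modp}

This section is devoted to the following result.

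\begin{thm}\label{transfer}
If $\cD(\g,e)$ is a Weyl field, then $(\g,e)$ has a $w$-chart for every
involution $w\in W$.
\end{thm}

We may assume that $d\geqslant1$.

\subsection{The $p$-center}
Choose a ring $A=\Z[1/n]$ over which the data of Section~\ref{sec:pre} are
defined, including the isomorphism in (i), generators of $U$ and $Z$, and
the Harish-Chandra isomorphism. Enlarging $n$, we may assume that
$S\to\h/W$ is flat over $A$ and smooth over the regular locus, and that
$S_0$ has geometrically integral fibers over $A$. Since $S_0$ is a
complete intersection, we may also assume that $A[S_0]$ has a finite
homogeneous basis, of size $\delta$ say, over a polynomial subring
$A[t_1,\dots,t_{2d}]$ with homogeneous $t_i\in A[S]$. For an $A$-algebra
$R$ put $U_R=U_A\otimes R$. This is the algebra of $M$-invariants in
$U(\g_R)/U(\g_R)\m_\chi$, since both have associated graded algebra
$R[S]$.

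Let $p$ be a large prime, $k_p=\overline{\mathbb F}_p$, $L_p=k_p(\h)$ and
$K_p=L_p^W$. We identify $K_p$ with the fraction field of
$Z_A\otimes k_p$ and put
$$U_p=U_{k_p}\otimes_{Z_A\otimes k_p}K_p .$$
We give $U_p$ the Kazhdan filtration with $K_p$ in degree $0$. Then
$\gr U_p=K_p[S_0]$ is a domain. Put $\cD_p=\Frac U_p$.

Let $\lambda\in\h(L_p)$ be the generic point, and let
$\mu_p=\lambda^p-\lambda$, computed coordinatewise in an
$\mathbb F_p$-basis. It is strongly regular and its image in $\h/W$ is
defined over $K_p$. Write $Y_p=Y_{\mu_p}$. The filtration of $K_p[Y_p]$
induced from $K_p[S]$ also has associated graded algebra $K_p[S_0]$.

Let $\xi:k_p[\g]\to U(\g_{k_p})$ be the $k_p$-algebra homomorphism with
$\xi(x)=x^p-x^{[p]}$ for $x\in\g_{\mathbb F_p}$. Its image is central, and
it is $G$-equivariant up to the Frobenius twist. For $P\in k_p[\g]^G$ the
Harish-Chandra image of $\xi(P)$ is $P(\lambda^p-\lambda)$; see
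\cite{Ve} and \cite[Section~3]{P3}. The next lemma is a form of the known
description of the $p$-center of a $W$-algebra; cf. \cite{GT}.

\begin{lem}\label{pcenter}
The map $\xi$ induces an isomorphism of $K_p[Y_p]$ onto a central
subalgebra $C_p\subset U_p$, which multiplies degrees by $p$. Let
$\Gamma_p=K_p[\xi(t_1),\dots,\xi(t_{2d})]$. Then $C_p$ is free over
$\Gamma_p$ of rank $\delta$, and $U_p$ is free over $\Gamma_p$ of rank
$\delta p^{2d}$, with a basis compatible with the filtration.
\end{lem}

\begin{proof}
For $x\in\m_{\mathbb F_p}$ we have $x^{[p]}=0$, as $x$ is nilpotent and
$p$ is large. So $\xi(x-\chi(x))=(x-\chi(x))^p$. Hence $\xi$ induces a map
from $k_p[e+\m^\perp]^M=k_p[S]$ to the center of $U_{k_p}$. By the formula
for $\xi(P)$ it induces a map $K_p[Y_p]\to U_p$. The associated graded map
is the $K_p$-linear Frobenius endomorphism of $K_p[S_0]$, which is
injective. The assertions on freeness hold for the associated graded
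algebras, and hence for the algebras themselves.
\end{proof}

In particular, $\cD_p=U_p\otimes_{C_p}\Frac C_p$ has dimension $p^{2d}$
over $\Frac C_p$.

\subsection{The Poisson bracket}
Let $\wt k_p$ be the ring of Witt vectors of length two over $k_p$. In
$U_{\wt k_p}$ invert the elements of $Z_A\otimes\wt k_p$ which are nonzero
modulo $p$. Then invert the $p$-th powers of the lifts of nonzero elements
of $C_p$; these powers are central. We obtain a flat $\wt k_p$-algebra
$\wt\cD_p$ with $\wt\cD_p/p\wt\cD_p=\cD_p$. Every element which is nonzero
modulo $p$ is invertible in it. The center of $\cD_p$ acquires the
$K_p$-bilinear Poisson bracket
$$\{a,b\}_p=p^{-1}[\wt a,\wt b]\bmod p,$$
where $\wt a,\wt b$ are arbitrary lifts.

\begin{lem}\label{bracket}
For $a,b\in K_p[Y_p]$ we have $\{\xi(a),\xi(b)\}_p=-\xi(\{a,b\})$.
\end{lem}

\begin{proof}
For the enveloping algebra and $a,b\in k_p[\g]$ this is the theorem of Kac
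and Radul \cite{KR}. It suffices to treat $a,b\in k_p[S]$. Choose
$a',b'\in k_p[\g]$ whose restrictions to $e+\m^\perp$ are the
$M$-invariant extensions of $a,b$. Lifts of $\xi(a),\xi(b)$ to
$U_{\wt k_p}$ can be represented by elements of $U(\g_{\wt k_p})$ which
reduce to $\xi(a'),\xi(b')$ modulo $p$. Products in the $W$-algebra are
computed on representatives. So the commutator of the lifts is represented
by $-p\,\xi(\{a',b'\})$. Finally, $\{a',b'\}$ restricts to $\{a,b\}$ by
the definition of Hamiltonian reduction.
\end{proof}

Now suppose that $x_i,y_i\in\cD$ satisfy \eqref{weyl} and \eqref{gen}. The
finitely many identities of Remark~\ref{special} are defined over a
finitely generated subring $R\subset\kk$ containing $A$. After localizing
$R$ we may assume that it is smooth over $\Z$, and that each element
which has to be inverted has a unit among its coordinates in a basis of
$U_R$ over $R$. For all large $p$ there is a homomorphism $R\to k_p$, and
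it lifts to $\wt k_p$ by smoothness. We obtain elements
$x_i,y_i\in\wt\cD_p$ satisfying \eqref{weyl} and \eqref{gen}. Their images
in $\cD_p$ have the form $ab^{-1}$ with $a,b\in U_p$ of degree at most
$c$, where $c$ does not depend on $p$.

\begin{lem}\label{darboux}
We have $N=d$. The elements $x_i^p,y_i^p\in\cD_p$ lie in $\Frac C_p$, and
they correspond under $\xi$ to Darboux coordinates on $Y_p$ over $K_p$.
\end{lem}

\begin{proof}
The Weyl algebra $A_N(K_p)$ is an Azumaya algebra of rank $p^{2N}$ over
$K_p[x^p,y^p]$; see \cite{BK}. Invert the nonzero central elements of its
image in $\cD_p$. The result is a division algebra of dimension $p^{2N}$
over its center $K_p(x^p,y^p)$, and it equals $\cD_p$ by \eqref{gen}. This
center contains $\Frac C_p$. Comparing transcendence degrees gives
$N\geqslant d$, and comparing dimensions gives $N\leqslant d$. Hence $N=d$
and $K_p(x^p,y^p)=\Frac C_p$. The relations \eqref{weyl} hold in
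$\wt\cD_p$ and imply that
$$[y_i^p,x_j^p]=p!\,\delta_{ij}=-p\,\delta_{ij}.$$
It remains to apply Lemma~\ref{bracket}.
\end{proof}

\subsection{A bound for the degrees}

\begin{lem}\label{bound}
Each of the Darboux coordinates in Lemma~\ref{darboux} is a quotient of
two elements of $K_p[Y_p]$ of degree at most $c(\delta+1)$.
\end{lem}

\begin{proof}
All degrees in this proof are taken in $U_p$. Let $\phi=(ab^{-1})^p$ be
one of the coordinates. Denote by $\Nm$ the determinant of left
multiplication on $\cD_p$ over $\Frac C_p$. Since $C_p$ is normal and
$U_p$ is finite over it, $\Nm U_p\subset C_p$. We have
$\phi^{p^{2d}}=\Nm\phi=(\Nm a/\Nm b)^p$. So for each prime $\mathfrak q$
of height one in $C_p$,
$$-\ord_{\mathfrak q}\phi\leqslant p^{1-2d}\ord_{\mathfrak q}\Nm b .$$
Let $\gamma\in\Gamma_p$ be the norm of $\Nm b$ from $C_p$ to $\Gamma_p$.
It is the determinant of $b$ acting on the free $\Gamma_p$-module $U_p$.
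Computing it in a basis compatible with the filtration, we get
$\deg\gamma\leqslant c\,\delta p^{2d}$. Factor
$\gamma=\mathrm{const}\cdot\prod\gamma_j^{n_j}$ into irreducibles in the
polynomial ring $\Gamma_p$, and put
$$Q=\prod_j\gamma_j^{\lfloor n_j/p^{2d-1}\rfloor}.$$
Then $\deg Q\leqslant c\,\delta p$. If $\Nm b$ vanishes along
$\mathfrak q$, then $\mathfrak q$ lies over some $\gamma_j$ and
$\ord_{\mathfrak q}\Nm b\leqslant n_j$. As $\ord_{\mathfrak q}\phi$ is an
integer, it follows that $\ord_{\mathfrak q}(Q\phi)\geqslant0$ for all
$\mathfrak q$. Hence $Q\phi\in C_p$. Degrees are additive, so
$\deg(Q\phi)\leqslant c\,\delta p+cp$. Now divide by $p$, using
Lemma~\ref{pcenter}.
\end{proof}

\subsection{Proof of Theorem~\ref{transfer}}
Let $E'$ and $E$ be the ultraproducts of the fields $L_p$ and $L_p^w$ with
respect to a nonprincipal ultrafilter on the primes. Then $E'/E$ is a
quadratic extension. The field $E$ contains the ultraproduct of the $k_p$,
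which is isomorphic to $\C$. The point $\mu=(\mu_p)\in\h(E')$ is strongly
regular and satisfies $\tau\mu=w\mu$.

Consider the $A$-scheme of finite type whose points consist of a regular
point of $\h/W$ and $2d$ pairs of polynomials on $S$ of degree at most
$c(\delta+1)$. The condition that the $2d$ quotients are defined on the
corresponding fiber, have the standard brackets, and give a birational map
to $\mathbb A^{2d}$, is constructible. By Lemmas~\ref{darboux}
and~\ref{bound} it is satisfied by a $K_p$-point lying over the image of
$\mu_p$, for all large $p$. By \L o\'s's theorem it is satisfied by the
resulting $E$-point. \qed

\section{Lattices along symplectic divisors}\label{sec:lat}

Let $E$ be a field of characteristic $0$ and let $\mu$ be strongly
regular, with image in $\h/W$ defined over $E$. Suppose that $Y_\mu$ has
Darboux coordinates $x_i,y_i$ over $E$. Fix an irreducible polynomial
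$\pi\in E[x,y]$. Let $F$ be the $\pi$-adic completion of
$E(Y_\mu)=E(x,y)$, with valuation $v$, valuation ring $\cO$ and residue
field $\kappa$. Let $X\in S(F)$ be the generic point of $Y_\mu$. Note that
$X$ may have a pole along $\pi=0$.

\begin{thm}\label{lattice}
There is an $\cO$-lattice in $\g_F$ which is stable under $\ad X$ and
self-dual for the Killing form.
\end{thm}

Let $T$ be the $F$-span of the derivations $\partial/\partial x_i$ and
$\partial/\partial y_i$ of $F$, and let $T_\cO$ be their $\cO$-span. Put
$$T_{\log}=\{D\in T_\cO\mid D\pi\in\pi\cO\}.$$
Elements of $T_{\log}$ do not decrease $v$. The map $D\mapsto DX$
identifies $T$ with $\g_F^f\cap[\g_F,X]$. The form $\omega$ induced on $T$
by $\omega_X$ is unimodular on $T_\cO$, because the coordinates are
Darboux.

\subsection{Norms and adapted triples}
By a \emph{norm} we mean a function $\nu:\g_F\to\Q\cup\{\infty\}$ such
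that $\nu([u,u'])\geqslant\nu(u)+\nu(u')$ and, for some basis $\{b_i\}$ of
$\g_F$,
$$\nu\Big(\sum a_ib_i\Big)=\min_i\big(v(a_i)+\nu(b_i)\big),\qquad
v\big(\det(b_i,b_j)\big)=2\sum_i\nu(b_i).$$
Its values are discrete, and $v((u,u'))\geqslant\nu(u)+\nu(u')$. The
associated graded space of $\g_F$ is a Lie algebra over
$\kappa[\pi^{\pm1}]$. Setting $\pi=1$ we get a $\Q/\Z$-graded Lie algebra
$\bar\g$ over $\kappa$. The condition on the determinant says that the
Killing form of $\bar\g$ is nondegenerate. Thus $\bar\g$ is semisimple,
and the condition does not depend on the choice of a basis with the first
property. An element $u$ with $\nu(u)\geqslant r$ has a \emph{symbol}
$\bar u\in\bar\g$ in degree $r$. An operator on $\g_F$ is \emph{bounded}
if it does not decrease $\nu$.

If $\nu$ is integer valued and $\nu(X)\geqslant0$, then
$\{u\mid\nu(u)\geqslant0\}$ is a lattice as in Theorem~\ref{lattice}. We
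shall construct such a norm.

An $\sll_2$-triple $(e',h',f')$ in $\g_F$ is \emph{adapted} to $(\nu,s)$,
where $s\in\Q$, if
$$\nu(e')\geqslant-s,\qquad \nu(h')\geqslant0,\qquad \nu(f')\geqslant s.$$
Its symbols then form a triple in $\bar\g$. The projections onto the
weight spaces of $h'$, onto $\g_F^{f'}$ along $[e',\g_F]$, and onto
$[f',\g_F]$ along $\g_F^{e'}$ are polynomials over $\Q$ in $\ad h'$,
$\ad e'\ad f'$ and $\ad f'\ad e'$, respectively. Hence they are bounded
and induce the corresponding projections of $\bar\g$.

\begin{lem}\label{decomp}
Let $(e',h',f')$ be adapted to $(\nu,s)$, and let
$X'\in e'+\g_F^{f'}$ satisfy $\nu(X')\geqslant-s$. Every $u\in\g_F$ can be
written uniquely as
$$u=\pr(u)+[a(u),X'],\qquad \pr(u)\in\g_F^{f'},\quad a(u)\in[f',\g_F].$$
Moreover, $\nu(\pr(u))\geqslant\nu(u)$ and $\nu(a(u))\geqslant\nu(u)+s$.
\end{lem}

\begin{proof}
It suffices to show that the map on symbols
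$$\bar\g^{\bar f'}\oplus[\bar f',\bar\g]\to\bar\g,\qquad
(z,a)\mapsto z+[a,\bar X'],$$
is bijective. This is clear if $\bar X'=\bar e'$. In general
$\bar X'-\bar e'$ has only nonpositive $\bar h'$-weights, so it changes
the map by a strictly triangular term.
\end{proof}

\begin{lem}\label{triple}
Let $s>0$ and $\nu(X)\geqslant-s$. Then the symbol $\bar X$ in degree $-s$
is nilpotent, and there is a triple $(e',h',f')$ adapted to $(\nu,s)$ with
$X-e'\in\g_F^{f'}$ and $\nu(X-e')>-s$.
\end{lem}

\begin{proof}
The characteristic polynomial of $\ad X$ has coefficients in
$E\subset\cO$. As $s>0$, it follows that $\bar X$ is nilpotent. By the
graded Jacobson-Morozov theorem it belongs to a homogeneous triple in
$\bar\g$. Lift this triple to a linear map $\sll_2(\Q)\to\g_F$, in degrees
$-s,0,s$. If this map is not a homomorphism, the leading term of its
defect is a homogeneous $2$-cocycle of $\sll_2$ with values in $\bar\g$.
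By Whitehead's lemma it can be removed by a correction of higher order.
Since $F$ is complete, these corrections converge to an adapted triple
$(e',h',f')$ with $\nu(X-e')\geqslant-s+\varepsilon$ for some
$\varepsilon>0$.

By Lemma~\ref{decomp} for $X'=e'$ we have $X=e'+z+[a,e']$, with
$z\in\g_F^{f'}$, $\nu(z)\geqslant-s+\varepsilon$ and
$\nu(a)\geqslant\varepsilon$. The series $\exp(-\ad a)$ converges to an
automorphism preserving $\nu$, and
$$\nu\big(\exp(-\ad a)X-e'-z\big)\geqslant-s+\nu(a)+\varepsilon .$$
Repeating this step increases $\nu(a)$ by at least $\varepsilon$ each
time. In the limit we get an automorphism which preserves $\nu$, acts
trivially on symbols, and moves $X$ into $e'+\g_F^{f'}$. Apply its inverse
to the triple.
\end{proof}

\subsection{Controlled maps}
A \emph{$\nu$-connection along} $D\in T_{\log}$ is a bounded operator on
$\g_F$ of the form $\nabla=D+\ad b$, $b\in\g_F$. Note that
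$\nabla X\in[\g_F,X]$.

\begin{defin}
Let $s\geqslant0$ and $\nu(X)\geqslant-s$, and let $V\subset[\g_F,X]$ be a
subspace. A linear map $\iota:V\to T$ is \emph{$(\nu,s)$-controlled} if
\begin{equation}\label{C1}
v\big(\omega(\iota u,\iota u')-\omega_X(u,u')\big)\geqslant
\nu(u)+\nu(u')+s\qquad(u,u'\in V),
\end{equation}
and along every $D\in T_{\log}$ there is a $\nu$-connection $\nabla$ with
\begin{equation}\label{C2}
v\big(\omega(\iota u,D)-\omega_X(u,\nabla X)\big)\geqslant\nu(u)
\qquad(u\in V).
\end{equation}
\end{defin}

In this case \eqref{C2} holds for \emph{every} $\nu$-connection along $D$.
Indeed, two of them differ by a bounded operator $\ad b$. Then
$\nu(b)\geqslant0$ because $\bar\g$ has no center, and
$\omega_X(u,[b,X])=-(b,u)$ has valuation at least $\nu(u)$.

\begin{lem}\label{extend}
Suppose that Lemma~\ref{decomp} applies with $X'=X$, and put
$V'=\g_F^{f'}\cap[\g_F,X]$. If $\iota:V'\to T$ is $(\nu,s)$-controlled,
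then so is $\iota\circ\pr:[\g_F,X]\to T$.
\end{lem}

\begin{proof}
Since $[f',\g_F]$ is orthogonal to $\g_F^{f'}$, formula \eqref{kks} gives
\begin{align*}
\omega_X(u,u')-\omega_X(\pr u,\pr u')&=(a(u),u'),\\
\omega_X(u,\nabla X)-\omega_X(\pr u,\nabla X)&=(a(u),\nabla X).
\end{align*}
By Lemma~\ref{decomp} the right-hand sides have valuations at least
$\nu(u)+\nu(u')+s$ and $\nu(u)$, respectively.
\end{proof}

The next lemma lowers the order of the pole of $X$.

\begin{lem}\label{step}
Let $s>0$ and let $\iota:[\g_F,X]\to T$ be $(\nu,s)$-controlled. Take
$(e',h',f')$ as in Lemma~\ref{triple} and put
$V'=\g_F^{f'}\cap[\g_F,X]$. There are a norm $\nu'$ and a rational number
$0\leqslant s'<s$ with the following properties.
\begin{itemize}
\item[(i)] We have $\nu'(X)\geqslant-s'$, and the triple is adapted to
$(\nu',s')$.
\item[(ii)] The map $\iota|_{V'}$ is $(\nu',s')$-controlled, and the
inequality \eqref{C1} for it is strict when $u,u'\ne0$.
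\item[(iii)] If $s'>0$, then any triple $(e'',h'',f'')$ given by
Lemma~\ref{triple} for $(\nu',s')$ has
$\dim\g_F^{f''}<\dim\g_F^{f'}$.
\end{itemize}
\end{lem}

\begin{proof}
Denote by $u_j$ the component of $u\in\g_F$ of $h'$-weight $j$. For
$t\in\Q$ put
$$\nu_t(u)=\min_j\big(\nu(u_j)+tj/2\big).$$
This is a norm, since the weight projections are bounded and the weights
of $\g_F$ add up to zero. The triple is adapted to $(\nu_t,s-t)$. Write
$X=e'+z$, so that $z=\sum_{j\leqslant0}z_j$ and $\nu(z_j)>-s$. Let $t$ be
the largest number in $(0,s]$ such that $t(1-j/2)\leqslant\nu(z_j)+s$ for
all $j\leqslant 0$. Put $\nu'=\nu_t$ and $s'=s-t$. Then (i) holds.

On $\g_F^{f'}$ we have $\nu'\leqslant\nu$. Since $s'<s$, this gives the
strict form of \eqref{C1}. For \eqref{C2} it is enough to find a
$\nu$-connection along $D$ which is also a $\nu'$-connection. Start with
any $\nu$-connection $\nabla$. Its values on the triple define a
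$1$-cocycle of $\sll_2(\Q)$ in $\g_F$. By the standard proof of
Whitehead's first lemma, this is the coboundary of an element $b$ obtained
by applying a polynomial in the Casimir operator to a $\Q$-linear
combination of
$$[e',\nabla f'],\qquad [h',\nabla h'],\qquad [f',\nabla e'].$$
Hence $\nu(b)\geqslant0$. Correcting $\nabla$ by $\ad b$ we get a
$\nu$-connection which annihilates the triple. It preserves the weight
spaces of $h'$, so it is bounded for $\nu'$. This proves (ii).

If $s'>0$, then $\nu'(z)=-s'$ by the maximality of $t$. So the symbol of
$X$ for $\nu'$ is a nilpotent element of the Slodowy slice
$\bar e'+\bar\g^{\bar f'}$ other than $\bar e'$. Such an element has a
smaller centralizer than $\bar e'$. This proves (iii).
\end{proof}

\subsection{Proof of Theorem~\ref{lattice}}
If $X\in\g_\cO$, we take the lattice $\g_\cO$. Suppose now that $X$ has a
pole. Call $\partial\in T_\cO$ \emph{transversal} if $\partial\pi$ is a
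unit of $\cO$.

\smallskip

\emph{Step 1: construction of the norm.} Write $X=e+\sum_{j\leqslant0}z_j$
with $z_j\in\g(j)_F$, and extend $v$ to $\g_F$ coordinatewise. Let $s_0>0$
be the least number with $v(z_j)\geqslant-s_0(1-j/2)$ for all $j$. Put
$$\nu_0(u)=\min_j\big(v(u_j)-s_0j/2\big),\qquad u_j\in\g(j)_F .$$
This is a norm, $\nu_0(X)\geqslant-s_0$, and $(e,h,f)$ is adapted to
$(\nu_0,s_0)$. Every $D\in T_{\log}$ is a $\nu_0$-connection. So the
inverse of the map $D\mapsto DX$ is $(\nu_0,s_0)$-controlled on
$\g_F^f\cap[\g_F,X]$: the differences in \eqref{C1} and \eqref{C2} vanish.
Compose it with the projection $\pr_0$ of Lemma~\ref{decomp} for $(e,h,f)$.
By Lemma~\ref{extend} we get a controlled map $\iota_0$ on $[\g_F,X]$.

Now apply Lemmas~\ref{step} and~\ref{extend} alternately. By
Lemma~\ref{step}(iii), we reach $s'=0$ after finitely many steps. We end
with a norm $\nu$ such that $\nu(X)\geqslant0$, a triple $(e',h',f')$
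adapted to $(\nu,0)$ with $X\in e'+\g_F^{f'}$, and a $(\nu,0)$-controlled
map
$$\iota:V'=\g_F^{f'}\cap[\g_F,X]\longrightarrow T$$
for which \eqref{C1} is strict. Let $(e_1,h_1,f_1)$ be the triple used in
the first application of Lemma~\ref{step}. By construction, the image of
$\iota$ is contained in
$$T_1=\iota_0\big(\g_F^{f_1}\cap[\g_F,X]\big).$$

\smallskip

\emph{Step 2: the space $T_1$ contains no transversal derivation.} In this
step symbols are taken for $\nu_0$. Suppose that $\partial\in T_1$ is
transversal, and put $D=\pi(\partial\pi)^{-1}\partial\in T_1$. For every
$a\in F^\times$ we have $v(Da-v(a)a)>v(a)$. Hence the symbol of $DX$ in
degree $-s_0$ is
$$-s_0\sum_j(1-j/2)\,\bar z_j=-s_0\big(\bar X-\tfrac12[\bar h,\bar X]\big).$$
It is nonzero by the minimality of $s_0$. Since $\bar X=\bar e_1$, it lies
in $[\bar\g,\bar e_1]$.

On the other hand, $DX=\pr_0(u)$ for some nonzero $u\in\g_F^{f_1}$. By
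Lemma~\ref{decomp}, $u=DX+[a,X]$ with $\nu_0(DX)\geqslant\nu_0(u)$ and
$\nu_0(a)\geqslant\nu_0(u)+s_0$. Taking symbols in degree $\nu_0(u)$ we
find that the nonzero element $\bar u$ lies in
$\bar\g^{\bar f_1}\cap[\bar\g,\bar e_1]=0$. This is a contradiction.

\smallskip

\emph{Step 3: the norm $\nu$ is integer valued.} Symbols are now taken for
$\nu$. The operator $\ad X$ is bounded and is annihilated by a separable
polynomial over $E$. So the projection onto $[\g_F,X]$ along the
centralizer of $X$, and the inverse of $\ad X$ on $[\g_F,X]$, are
polynomials in $\ad X$ over $E$, and are bounded. It follows that
\begin{equation}\label{bdd}
v(\omega_X(u,u'))\geqslant\nu(u)+\nu(u'),\qquad u,u'\in[\g_F,X],
\end{equation}
and that $\omega_X$ induces $\omega_{\bar X}$ on symbols. Together with
Lemma~\ref{decomp}, it also shows that the symbols of $V'$ span
$\bar V'=\bar\g^{\bar f'}\cap[\bar\g,\bar X]$. The form $\omega_{\bar X}$
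is nondegenerate on $\bar V'$, because $[\bar\g,\bar X]$ is the orthogonal
direct sum of $\bar V'$ and $[[\bar f',\bar\g],\bar X]$.

The element $\bar X$ has degree $0$, and $\ad\bar X$ has the same
characteristic polynomial as $\ad X$. So $\bar X$ is regular semisimple,
and the nonzero eigenvalues of $\ad\bar X$ are simple. Over an algebraic
closure of $\kappa$ the root spaces for its centralizer are therefore
homogeneous. Opposite root spaces have opposite degrees, being paired by
the Killing form, and their brackets span the centralizer. Thus the
centralizer has degree $0$, and $\bar\g_\theta\subset[\bar\g,\bar X]$ for
all $\theta\ne0$ in $\Q/\Z$.

Suppose that $\bar\g_\theta\ne0$ for some $\theta\ne0$. The triple has
degree $0$, so $\bar V'_\theta=\bar\g_\theta^{\bar f'}\ne0$. This space is
dual to $\bar V'_{-\theta}$. Hence there are $u_1,u_2\in V'$ with
$$-1<\nu(u_i)<0,\qquad \nu(u_1)+\nu(u_2)=-1,\qquad
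v(\omega_X(u_1,u_2))=-1.$$
Put $D_i=\iota u_i\in T_1$. The strict form of \eqref{C1} gives
$v(\omega(D_1,D_2))=-1$. For $D\in T_{\log}$, the inequalities \eqref{C2}
and \eqref{bdd} give $v(\omega(D_i,D))>-1$, that is,
$\omega(D_i,D)\in\cO$.

Let $H\in T_\cO$ be defined by $\omega(H,D)=D\pi$. Since $T_\cO$ is
self-dual, the lattice dual to $T_{\log}$ is $T_\cO+\cO\pi^{-1}H$. So
$D_i=D_i'+c_i\pi^{-1}H$ with $D_i'\in T_\cO$ and $c_i\in\cO$. Put
$$\partial=c_1D_2-c_2D_1=c_1D_2'-c_2D_1'\in T_1\cap T_\cO .$$
Then $\omega(D_1,D_2)=\omega(D_1',D_2')+\pi^{-1}\partial\pi$. Hence
$\partial$ is transversal, contrary to Step~2. So $\bar\g=\bar\g_0$, which
means that $\nu$ is integer valued. \qed

\section{Line bundles and Springer fibers}\label{sec:lb}

\subsection{Springer theory}
In this section the ground field is $\C$. Let $\cB$ be the flag variety
and $\wt\g=\{(x,\mathfrak b)\in\g\times\cB\mid x\in\mathfrak b\}$. For a
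subvariety $V\subset\g$ let $\wt V$ be its preimage in $\wt\g$, and let
$\cB_x$ be the fiber over $x$. The action of $W$ by deck transformations
over the regular semisimple locus extends to the derived direct image of
the constant sheaf of $\wt\g$ \cite{Lu}. So $W$ acts on the rational
homology and cohomology of every $\wt V$, compatibly with inclusions and
with conjugation by $G$. On $H_2(\wt\g,\Q)=H_2(\cB,\Q)$ this is the
reflection representation.

For a simple root $\beta$, a \emph{line of type $\beta$} is a fiber of the
projection of $\cB$ to the variety of minimal parabolic subalgebras of
type $\beta$. Its class is the coroot $\beta^\vee$. The line bundle
$\cL_\alpha$ on $\cB$ attached to a root $\alpha$ has degree
$\pm\langle\alpha,\beta^\vee\rangle$ on it.

By a theorem of Slodowy, the natural map $\wt S\to\h$ is a trivial
$C^\infty$ fiber bundle, and $\cB_e\subset\wt S$ is a homotopy
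equivalence; see \cite[Section~4.2]{S2} and \cite[Section~5]{LNSS}. For
regular $\mu\in\h$ the fiber over $\mu$ gives an embedding
$i_\mu:Y_\mu\to\wt S$ which induces an isomorphism on integral cohomology.
We have $Y_{w\mu}=Y_\mu$, and $i_{w\mu}^*=i_\mu^*\circ w$ on rational
cohomology for an involution $w$. If $\mu$ is strongly regular, the fiber
of $i_\mu^*\cL_\alpha$ at $X$ is the eigenline of $\ad X$ with eigenvalue
$\alpha(\mu)$.

\begin{prop}\label{parity}
Suppose that $(\g,e)$ has a $w$-chart, and let $\alpha$ be a root with
$w\alpha=-\alpha$. Then there is $\eta\in H^2(\wt S,\Z)$ such that
$c_1(\cL_\alpha)=\eta-w\eta$ in $H^2(\wt S,\Q)$.
\end{prop}

\begin{proof}
Let $E'/E$, $\tau$, $\mu$ and $x_i,y_i$ be the data of the chart. Let $Y'$
be the base change of $Y_\mu$ to $E'$, and let $\cL$ be the bundle of
eigenlines with eigenvalue $\alpha(\mu)$ on $Y'$. Since
$\tau(\alpha(\mu))=-\alpha(\mu)$, the Killing form pairs $\cL$ perfectly
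with its conjugate. Choose a nonzero rational section $\sigma$ of $\cL$
and put
$$a=(\sigma,\tau\sigma)\in E(x,y)^\times .$$
On $Y'$ we have
$\operatorname{div}a=\operatorname{div}\sigma+\tau\operatorname{div}\sigma$.

Let $\pi\in E[x,y]$ be a polynomial which is irreducible over $E'$. Take
the lattice $\Lambda$ of Theorem~\ref{lattice} and extend scalars to the
unramified field extension $F\otimes_EE'$. The projections onto the
eigenspaces of $\ad X$ are polynomials in $\ad X$ over $E'$. So
$\Lambda\otimes_EE'$ is the direct sum of its intersections with the
eigenspaces. The two intersections for the eigenvalues $\pm\alpha(\mu)$
are dual to each other and are interchanged by $\tau$. If $\sigma$ is
$\pi^l$ times a generator of the first one, then $v(a)=2l$.

Every other irreducible polynomial over $E$ is a constant multiple of
$q\cdot\tau q$ for some $q\in E'[x,y]$. By unique factorization we get
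$a=\mathrm{const}\cdot b\cdot\tau b$ with $b\in E'(x,y)^\times$. So the
divisor $\Delta$ of $\sigma/b$ on $Y'$ satisfies $\Delta+\tau\Delta=0$.
Thus $\Delta=\Delta_+-\tau\Delta_+$, where $\Delta_+$ is its positive
part. Consequently
\begin{equation}\label{cobound}
\cL\simeq\cM\otimes\tau^*\cM^{-1}
\end{equation}
for a line bundle $\cM$ on $Y'$.

These data are defined over a finitely generated $\tau$-stable
$\C$-subalgebra of $E'$, over which $\mu$ is strongly regular. Its
spectrum is an irreducible complex variety $B$ with an involution $\tau$
and a map $\mu:B\to\h$ satisfying $\mu(\tau z)=w\mu(z)$. We may regard
$\cM$ as a line bundle on $B\times_\h\wt S$, which is a trivial bundle
over the connected space $B(\C)$. Hence there is a single class
$\eta\in H^2(\wt S,\Z)$ with $c_1(\cM_z)=i_{\mu(z)}^*\eta$ for all
$z\in B(\C)$. By \eqref{cobound},
$$i_{\mu(z)}^*c_1(\cL_\alpha)=c_1(\cM_z)-c_1(\cM_{\tau z})
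=i_{\mu(z)}^*(\eta-w\eta),$$
and the assertion follows.
\end{proof}

\subsection{Pairs without a chart}

\begin{thm}\label{nochart}
If $(\g,e)$ is not listed, then there is an involution $w\in W$ for which
it has no $w$-chart.
\end{thm}

\begin{proof}
We shall find an involution $w$, a root $\alpha$ with $w\alpha=-\alpha$,
and a class $m\in H_2(\wt S,\Z)$ such that $wm=-m$ rationally and
$\langle c_1(\cL_\alpha),m\rangle$ is odd. This suffices, because the
conclusion of Proposition~\ref{parity} would give
$\langle c_1(\cL_\alpha),m\rangle=2\langle\eta,m\rangle$. Since $\wt S$ is
the product of the corresponding varieties for the simple factors, we may
assume that $\g$ is simple.

As $e$ is not regular, it lies in the closure of the subregular orbit. So
$S$ contains a subregular nilpotent element $e'$. The fiber
$\cB_{e'}\subset\wt S$ is a Dynkin curve, with the following properties;
see \cite[Section~3.10]{St} and \cite[Sections~6--8]{S1}. It is a union of
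lines, whose classes form a basis of $H_2(\cB_{e'},\Z)$. Every type
occurs, and there is exactly one line of each short type; in the simply
laced case all roots count as short. The centralizer $G_{e'}$ permutes the
lines of each type transitively. In particular, the $W$-equivariant map
\begin{equation}\label{inv}
H_2(\cB_{e'},\Q)^{G_{e'}}\longrightarrow H_2(\cB,\Q)
\end{equation}
is an isomorphism.

Choose a subdiagram $J$ of the Dynkin diagram, and adjacent simple roots
$\alpha,\beta\in J$, according to the following table.
$$
\begin{array}{c|c|c|c|c}
\g & J & \alpha & \beta & \langle\alpha,\beta^\vee\rangle\\ \hline
D_n\ (n\geqslant4),\ E_6,\ E_7,\ E_8 & D_4 & \text{short} & \text{short} & -1\\
C_n\ (n\geqslant3),\ F_4 & C_3 & \text{short} & \text{short} & -1\\
G_2 & G_2 & \text{long} & \text{short} & -3\\
B_n\ (n\geqslant2) & B_2 & \text{short} & \text{long} & -1
\end{array}
$$
Let $w$ be the longest element of the Weyl group of $J$. It acts by $-1$
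on the span of $J$. Let $m$ be the class of a line of type $\beta$ in
$\cB_{e'}$. Then $\langle c_1(\cL_\alpha),m\rangle$ is odd, and $m+wm$ maps
to $\beta^\vee+w\beta^\vee=0$ in $H_2(\cB,\Q)$.

In the first three rows $m$ is invariant under $G_{e'}$, and hence so is
$m+wm$. So $m+wm=0$ by \eqref{inv}. In the last row $e$ is neither regular
nor subregular. For such elements in type $B_n$, the restriction map
$H^2(\cB,\Q)\to H^2(\cB_e,\Q)$ is an isomorphism by
\cite[Theorem~1.3]{LNSS}. Thus $H_2(\wt S,\Q)\to H_2(\cB,\Q)$ is injective,
and again $m+wm=0$.
\end{proof}

\section{Subregular $W$-algebras associated with $\so_{2n+1}$}\label{sec:B}

\begin{prop}\label{subreg}
If $\g=\so_{2n+1}$, $n\geqslant2$, and $e$ is subregular, then
$\cD(\g,e)\simeq\Frac A_1(K)$.
\end{prop}

\begin{proof}
The element $e$ has Jordan type $(2n-1,1,1)$ and is regular in the first
summand of
$$\g=\so_{2n-1}\oplus(\kk^{2n-1}\otimes\kk^2)\oplus\so_2 .$$
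The torus $SO_2$ centralizes the triple and acts on $S$ and $U$. Its Lie
algebra embeds in $U$, and acts on $U$ by commutators
\cite[Section~2]{P2}. From the decomposition we see that $\kk[S]$ is freely
generated by a generator $t$ of $\so_2$, of degree $2$; elements
$z_1,\dots,z_{n-1}$ of weight $0$ and degrees $4,8,\dots,4n-4$; and elements
$x,y$ of weights $1,-1$ and degree $2n$.

The basic invariants $c_1,\dots,c_n$ have weight $0$ and degrees
$4,8,\dots,4n$. Their differentials have rank $n-1$ at the subregular
element $e$ \cite[Section~8.3]{S1}, and $c_n$ has no linear term for
reasons of degree. So we may take $z_i=c_i$ for $i<n$. Then
$$c_n=\gamma\,xy+P(t,c_1,\dots,c_{n-1})$$
for a constant $\gamma$ and a polynomial $P$. Here $\gamma\ne0$, since
otherwise $S_0$ would be cut out in the space with coordinates $t,x,y$ by a
multiple of $t^{2n}$, whereas it is a reduced surface. Hence
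$\kk[S]^{SO_2}=\kk[t,c_1,\dots,c_n]$, and so $U^{SO_2}=Z[t]$.

Lift $x$ and $y$ to weight vectors of $U$, and normalize $t$ so that
$[t,x]=x$. The algebra $U$ is generated by $Z,t,x,y$, and $yx\in Z[t]$.
Therefore $\cD$ is generated over $K$ by $x$ and $x^{-1}t$. These elements
satisfy $[x^{-1}t,x]=1$, and $A_1(K)$ is simple, so the claim follows.
\end{proof}

\section{Gelfand-Kirillov conjecture}\label{sec:GK}

\subsection{Proof of Theorem I}
If $\cD(\g,e)$ is a Weyl field, then $(\g,e)$ is listed by
Theorems~\ref{transfer} and~\ref{nochart}.

Conversely, $U(\g,e)$ is the tensor product of the algebras
$U(\g_i,e_i)$. Weyl generators of the skew fields $\cD(\g_i,e_i)$ together
give Weyl generators of $\cD(\g,e)$ over $K$. So we may assume that $\g$
is simple. In case (b) we have $U=Z$, and case (c) is
Proposition~\ref{subreg}.

In case (a) we have $U(\gl_n,e)=U(\sll_n,e)\otimes\kk[z]$. The skew field
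of fractions of this algebra is a Weyl field by \cite[Theorem~I]{FMO}, and
its center is $K(z)$ by Lemma~\ref{center}. By Remark~\ref{special}, the
relations \eqref{weyl} and \eqref{gen} survive the substitution of all but
finitely many constants for $z$. So $\cD(\sll_n,e)$ is a Weyl field. \qed

\subsection{Proof of Theorem II}
The first assertion is the case $e=0$ of Theorem~I, as the zero element of
a simple Lie algebra is never regular, and is subregular only in type
$A_1$. Suppose that the skew field in the last assertion is a Weyl field.
This remains true if $m$ and $l$ are increased, so we may assume that
$m=l$. Since $\Frac U(\sll_2)\simeq\Frac\big(A_1(\kk)\otimes\kk[t]\big)$,
the skew field is then isomorphic to
$\cD\big(\g\oplus\sll_2^{\oplus m},(e,0)\big)$. By Theorem~I, the pair
$(\g,e)$ is listed. \qed

\subsection{Proof of Theorem III}
Generators as in the theorem would be Darboux coordinates on the generic
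fiber of $S\to\h/W$. They are defined over a finitely generated subfield
of $\kk$, which can be embedded in $\C$. For any involution $w$ take
$E'=\C(\h)$, its fixed field $E$ under $w$, and the generic point $\mu$ of
$\h$. We obtain a $w$-chart for every $w$, contrary to
Theorem~\ref{nochart}. \qed

\begin{remark}
The paper \cite{Ng} is summarized in \cite[Section~1.1]{P3} as proving the
conjecture for the semidirect products of $\sll_n$, $\so_n$ and
$\spp_{2n}$ with their standard modules. We have not been able to consult
it, and nothing from it is used above. Localization along the abelian ideal
reduces $\spp_{2n+2}\ltimes\kk^{2n+2}$ to $\spp_{2n}$, up to Weyl and
central variables. So for $n\geqslant2$ the last assertion of Theorem~II
conflicts with a literal reading of that summary. For $\so_n$ the same
reading is already at odds with the failure of stable rationality proved in
\cite{CKPR}.
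\end{remark}

\end{document}
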